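\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\uu}{{\bf u}}
\newcommand{\ff}{{\bf f}}
\newcommand{\ee}{{\bf e}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cO}{{\cal O}}
\newcommand{\I}{{\rm i}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\one}{{\bf 1}}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\proof}{\noindent{\bf Proof:\ }}
\newcommand{\QED}{\mbox{}\hfill QED\medskip}

\begin{document}

\title{Convergence of steady Navier-Stokes flows on $\R^2$\\
to the Schlichting-Bickley jet}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the far field of a plane viscous fluid, at rest at infinity, which is
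driven by a localized force with nonzero resultant. We assume that the steady
flow has a finite Dirichlet integral, is symmetric about an axis, and that far
from the origin its vorticity has one sign on each side of that axis. We prove
that every such flow converges, in scaling variables, to the laminar jet of
Schlichting and Bickley whose momentum equals the net force. No smallness and no
rate of decay are assumed. Flows of this kind exist for all small symmetric
forces with nonzero resultant, and for a class of arbitrarily large ones. For
these forces, our result establishes the jet asymptotics conjectured by Guillod
and Wittwer, at leading order.
\end{abstract}

\section{Introduction}\label{intro}

We consider a viscous incompressible fluid in the plane, kept in steady motion by
a smooth, compactly supported force $\ff$. In units where the density and the
viscosity are equal to one, the velocity $\uu$ and the pressure $p$ satisfy
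\begin{equation}\label{NS}
 (\uu\cdot\nabla)\uu=\Delta\uu-\nabla p+\ff\ ,\quad \dv\uu=0\ ,\quad
 \lim_{|z|\to\infty}\uu(z)=0\ ,
\end{equation}
where $z=(x,y)\in\R^2$. We choose the axes so that the net force is
$\int_{\R^2}\ff=(F,0)$. The rescaling $\uu(z)\mapsto\lambda\uu(\lambda z)$
changes $F$ into $\lambda F$. Thus a nonzero net force is never small when seen
from far away.

In three dimensions, the far field of small steady flows is given by the Landau
jets, as was proved by A.~Korolev and V.~\v Sver\'ak \cite{KS}. In the plane,
the Stokes system has no decaying solution if $F\ne0$, and much less is known.
Solutions with $\nabla\uu\in L^2$ have been studied since the work of J.~Leray,
see \cite{GiW,Am} and the survey \cite{KR}. They always have a uniform limit at
infinity \cite{KPR}, but that result comes with no rate. J.~Guillod, M.~Korobkov
and X.~Ren \cite{GKR} solved \eqref{NS} for arbitrary $\ff$ with $F=0$.
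Solutions with algebraic decay have been constructed under several symmetries
\cite{Ya}, which imply $F=0$, or near a rapidly rotating flow \cite{HW}.

What does the flow look like at large distances if $F\neq0$? Boundary layer
theory has had an answer since the work of H.~Schlichting \cite{Sc} and
W.~Bickley \cite{Bi}. If $F>0$, the momentum should be carried away by a thin
self-similar jet, with stream function
\begin{equation}\label{jet}
 \psi_B(x,y)=6\alpha\,x^{1/3}\tanh\Bigl(\frac{\alpha y}{x^{2/3}}\Bigr)\ ,
 \quad x>0\ ,\qquad \alpha=\Bigl(\frac F{48}\Bigr)^{1/3}.
\end{equation}
We set $u_B=\partial_y\psi_B$ and $\omega_B=-\partial_y^2\psi_B$ for $x>0$, and
$\omega_B=0$ for $x\le0$. The jet solves Prandtl's equation, but not \eqref{NS}.
On the basis of formal expansions and numerical simulations, J.~Guillod and
P.~Wittwer conjectured that, for a large class of forces with $F\ne0$, problem
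\eqref{NS} has a solution with a two-term expansion at infinity whose dominant
part is \eqref{jet}, see Conjecture~1 in \cite{GuW}. To our knowledge, no
solution of \eqref{NS} has been shown to approach this profile. The nearest
rigorous results concern the Blasius layer on a plate, either within Prandtl's
equation \cite{Se} or for small viscosity and nearly self-similar data
\cite{IM}. There the outer stream does not vanish.

In this paper we prove that the jet is the far field of a whole class of flows.
A vector field is called {\it symmetric} if its first component is even in $y$
and its second component is odd. Let $\uu$ be any symmetric solution of
\eqref{NS} with $\nabla\uu\in L^2$ and $F\ne0$, whose vorticity $\omega=\rot\uu$
satisfies $y\,\omega\ge0$ for large $|z|$. We show that $F>0$ and that
\begin{equation}\label{result}
 \omega=\omega_B+o\bigl(|z|^{-1}\bigr)\ ,\qquad
 \uu=(u_B,0)+o\bigl(|z|^{-1/3}\bigr)\ ,\qquad |z|\to\infty\ .
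\end{equation}
The first relation holds uniformly in the plane, and the second one uniformly in
any region $|y|\le Kx^{2/3}$, $x>0$. We also show that such solutions exist if
$\ff$ is symmetric and either satisfies $y\rot\ff\ge0$ or has small amplitude.
This settles the leading order of the conjecture for these forces. We do not
obtain the second term of the conjectured expansion, nor the potential flow of
size $|z|^{-2/3}$ which is expected outside the jet, and we do not treat
nonsymmetric flows.

Our use of scaling variables is in the spirit of the work of Th.~Gallay and C.E.~Wayne \cite{GaW} on
long-time asymptotics in $\R^3$. They work with the vorticity, which is better
localized than the velocity, pass to scaling variables, and determine the
self-similar limit from moments of the vorticity on which the nonlinearity acts
in a simple way. We also use the vorticity and scaling variables, with $x$ in the role of time. Since the limiting
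equation is now nonlinear, their spectral analysis is replaced by a compactness
argument of the type introduced in \cite{Ka}.

Two further ingredients are needed. The first is an {\it angular} moment of the
vorticity, to which the nonlinearity contributes with a definite sign. It is
related to the monotone motion of positive vorticity along a wall, which was used
for the Euler equation in \cite{ISG,LNX}. The second ingredient addresses the
main difficulty: a priori the flow could oscillate in $x$ on the scale of its
width, and the resulting Reynolds stresses would invalidate Prandtl's equation.
We exclude this by an identity which compares $\uu$ with $(\sqrt{2\Phi},0)$,
where $\Phi=p+\frac12|\uu|^2$. It was suggested by the isoperimetric argument of
P.-L.~Lions \cite{Li}, and may be viewed as a viscous counterpart of rigidity
theorems for shear flows such as \cite{HN}.

We proceed as follows. Section~\ref{decay} contains upper bounds on $\omega$ and
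$\Phi$, and Section~\ref{rigid} the identity just mentioned. In
Section~\ref{scaling} we show that the rescaled flow converges in the mean, by
reduction to the porous medium equation with a point source. The pointwise result
\eqref{result} is Theorem~\ref{main} in Section~\ref{pointwise}. In
Section~\ref{exist} we construct solutions to which it applies.
Appendix~\ref{kernel} gathers the estimates that rely only on the Biot-Savart
law.

\medskip\noindent{\bf Notation.} Vector fields are written in boldface. We
identify $z$ with $x+\I y$, and set $\theta=\arg z$,
$\nabla^\perp=(-\partial_y,\partial_x)$, $H=\{y>0\}$, $B_r=\{|z|<r\}$.
{\it Integrals are taken over $H$, or over the part of the indicated set which
lies in $H$, unless $\R^2$ is specified.} We use the regions
\[
\begin{array}{ll}
 A_r=\{z\in H\,|\,r<|z|<2r\}\ ,&\Sigma_r=A_r\cap\{\theta>\pi/8\}\ ,\\
 A_r'=\{z\in H\,|\,r/2<|z|<4r\}\ ,&\Sigma'_r=A'_r\cap\{\theta>\pi/16\}\ ,
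\end{array}
\]
where $r$ is always large. We write $g\lesssim h$ if $g\le Ch$ for a constant $C$
which may depend on the solution, but not on the large parameters $r,R$.

\section{Decay estimates for the vorticity equation}\label{decay}

Let $\ff\in C_c^\infty(\R^2)^2$ be symmetric. We say that a smooth symmetric
solution of \eqref{NS} is {\it admissible} if $\nabla\uu\in L^2(\R^2)$ and if
$\omega\ge0$ in $H\setminus B_{R_0}$ for some $R_0\ge1$. Until the end of
Section~\ref{pointwise} we fix such a solution, and take $R_0$ so large that
$\ff$ is supported in $B_{R_0}$. We write $\uu=(\psi_y,-\psi_x)$ with $\psi$ odd
in $y$. Then $\omega=-\Delta\psi$ vanishes on the axis $y=0$, and
\begin{equation}\label{vort}
 \uu\cdot\nabla\omega-\Delta\omega=\rot\ff\ ,\qquad
 \nabla\Phi=-\omega\nabla\psi+\nabla^\perp\omega+\ff\ .
\end{equation}
As $\uu$ is bounded, local elliptic estimates show that $\nabla\omega\in L^2$ and
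that $\omega\to0$ at infinity. The pressure has a uniform limit at infinity
\cite{GiW}, which we take to be zero. Outside $B_{R_0}$ the maximum principle
applies to $\omega$, and also to $\Phi$ because
$\Delta\Phi-\uu\cdot\nabla\Phi=\omega^2$. On the axis,
\begin{equation}\label{mono}
 \Phi_x(x,0)=-\omega_y(x,0)\le0\ ,\quad |x|>R_0\ .
\end{equation}

For $t\in\R$, let $\theta_t=\arg(z-t)$. According to Lemma~\ref{BS},
\begin{equation}\label{form}
\begin{split}
 -\int\omega\,\uu\cdot\nabla\theta_t&=\iint k_t(z,z')\,\omega(z)\omega(z')\ ,\\
 k_t(z,z')&=\frac{yy'\,(|z-t|^2-|z'-t|^2)^2}{2\pi\,|z-t|^2|z'-t|^2\,d^2}\ge0\ ,
\end{split}
\end{equation}
where $d=|z-z'||z-\bar z'|$. We denote by $N(t)$ the double integral in
\eqref{form} with $\omega$ replaced by its positive part $\omega_+$.

\begin{lemma}\label{angular}
For $t\le-2R_0$, we have
\begin{equation}\label{Nbound}
 N(t)+\pi|\Phi(t,0)|\le\frac F{2|t|}+\frac C{t^2}\ .
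\end{equation}
In particular, $F\ge0$.
\end{lemma}

\proof We multiply the vorticity equation by the bounded harmonic function
$\theta_t$. A cut-off at radius $R$ produces an error
$\lesssim R^{-1}\int_{A_R}|\omega|$, which tends to zero since $\omega\in L^2$.
Hence
\begin{equation}\label{thetaid}
 -\int\omega\,\uu\cdot\nabla\theta_t+\pi\int_{-\infty}^t\omega_y(x,0)\dd x
 =\int\theta_t\rot\ff=\frac F{2|t|}+O(t^{-2})\ .
\end{equation}
By \eqref{mono}, the second term equals $-\pi\Phi(t,0)=\pi|\Phi(t,0)|$. The
negative part of $\omega$ is supported in $B_{R_0}$, and for $z'\in B_{R_0}$,
\[
 k_t(z,z')\lesssim\frac y{|z-\bar z'|^2}\Bigl(\frac1{|z-t|^2}+\frac1{t^2}\Bigr)
 \lesssim\frac1{t^2}\Bigl(\frac y{|z-t|^2}+\frac y{|z-x'|^2}\Bigr)\ .
\]
Since $u_1$ is bounded on the axis, \eqref{BSlaw} shows that the first term in
\eqref{thetaid} is at least $N(t)-Ct^{-2}$. \QED

For $S=A_r$ or $S=\Sigma_r$, we define
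\begin{gather*}
 M(S)=1+\int_{S'}\omega+\frac1r\int_{S'}|\uu|
 +\int_{\partial S'\cap\{y=0\}}|u_1|\dd x\ ,\\
 I(S)=r^{-8}+\int_{S'}\frac{|\nabla\omega|^2}{\hat\omega}\ ,\qquad
 \hbox{where }\ \hat\omega=\omega+|z|^{-10}\ .
\end{gather*}
We also set $\Omega(r)=\sup_{|z|\ge r}|\omega|$ and
\[
 e(r)=r^{-1/13}+\int_{-16r}^{-r/16}\bigl(u_1^2+|\Phi|\bigr)(x,0)\dd x\ .
\]
In Lemma~\ref{kin} we deduce from \eqref{Nbound} that
\begin{gather}
 e(r)\lesssim1\ ,\qquad M(\Sigma_r)^2\lesssim r\,e(r)\ ,\qquad
 \int_{B_r}|\uu|\lesssim r^{3/2}\log r\ ,\label{kin1}\\
 M(A_r)\lesssim r^{1/2}+r\,\Omega(r/4)^{1/3}\ ,\qquad
 \sup_{A_r}|\uu|^2\lesssim r^{-1}+\Omega(r/2)M(A_r)\ .\label{kin2}
\end{gather}
To close these estimates, we use the Bernoulli function.

\begin{lemma}\label{band}
Let $S=A_r$ or $\Sigma_r$, let $E\subset\R$ be an open interval of length $\ell$,
and let $S_E=S\cap\{\Phi\in E\}$. Then
\[
 \int_{S_E}|\nabla\Phi|\le\int_{S_E}\bigl(\omega|\uu|+|\nabla\omega|\bigr)
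 \lesssim\Bigl(\int_{S_E}\hat\omega\Bigr)^{1/2}\bigl(\ell M(S)+I(S)\bigr)^{1/2}.
\]
\end{lemma}

\proof Choose $T$ such that $T'=\one_E$ and $|T|\le\ell$. Let $\chi$ be a cut-off
function which equals $1$ on $S$, vanishes on $H\setminus S'$, and satisfies
$|\nabla\chi|\lesssim1/r$. By \eqref{vort},
\[
 \int_{\Phi\in E}\chi\,\omega|\uu|^2=-\int\chi\nabla T(\Phi)\cdot\nabla\psi
 +\int_{\Phi\in E}\chi\,\uu\cdot\nabla\omega\ .
\]
After an integration by parts, the first term on the right is
$\lesssim\ell M(S)$. In the second one we use
$2|\uu\cdot\nabla\omega|\le\hat\omega|\uu|^2+|\nabla\omega|^2/\hat\omega$. This
gives $\int_{S_E}\hat\omega|\uu|^2\lesssim\ell M(S)+I(S)$, and the Cauchy-Schwarz
inequality yields the result. \QED

\begin{proposition}\label{upper}
On $A_r$ we have $\omega\lesssim r^{-1}$, $\Phi\le Cr^{-2/3}$, and
$|\uu|\lesssim r^{-1/6}$. Moreover,
\begin{equation}\label{upperint}
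 M(A_r)\lesssim r^{2/3}\ ,\quad I(A_r)\lesssim r^{-2/3}\log r\ ,\quad
 \int_{A_r}|\nabla\omega|^2\lesssim r^{-5/3}\ ,
\end{equation}
and $|\Phi|\lesssim r^{-2/3}$ on some circle $|z|=\rho\in(r,2r)$.
\end{proposition}

\proof Let $Q(r)$ be the infimum over $\rho\in[R_0,r]$ of the integral of
$\omega|\uu|+|\nabla\omega|$ on the upper half-circle of radius $\rho$. Testing
the vorticity equation with $\min(\omega,\ell)$ in $H\setminus B_\rho$, we find
\begin{equation}\label{level}
 \int_{|z|>r,\ \omega<\ell}|\nabla\omega|^2\le\ell\,Q(r)\ ,\quad\ell>0\ .
\end{equation}
A sum over dyadic values of $\ell$ gives $I(A_r)\lesssim r^{-8}+Q(r/2)\log r$.

Take $\ell=\Omega(2r)$. By the maximum principle, $\omega$ takes all values in
$(0,\ell)$ on each half-circle in $A_r$. The integral of $|\nabla\omega|$ over
$A_r\cap\{\ell/2<\omega<\ell\}$ is therefore at least $r\ell/2$. This set has area
at most $2\ell^{-1}\int_{A_r}\omega$, so that \eqref{level} implies
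\begin{equation}\label{length}
 r^2\ell^2\lesssim Q(r)\int_{A_r}\omega\ .
\end{equation}

Next, write $M=M(A_r)$, $I=I(A_r)$, and take
$\ell=K(M^2/r^2+\sqrt{MI}/r+1/r)$ with $K$ a large constant. Lemma~\ref{band}
with $E=(-\ell,\ell)$ provides a half-circle in $A_r$ on which the integral of
$(\omega|\uu|+|\nabla\omega|)\one_{|\Phi|<\ell}$ is less than $\ell/2$. At its
left end, $|\Phi|\le\ell/2$ by \eqref{Nbound}. Hence $|\Phi|<\ell$ on the whole
half-circle, and $Q(2r)\le\ell$.

Now let $Z(r)=1+r^{2/3}Q(r)+(r\Omega(r))^{4/5}$. By \eqref{kin2},
$M\lesssim r^{2/3}Z(r/4)^{5/12}$. The last two paragraphs show that
\[
 (r\Omega(2r))^2\lesssim Z(r/4)^{17/12}\ ,\qquad
 r^{2/3}Q(2r)\le r^{2/3}\ell\lesssim Z(r/4)^{5/6}\ .
\]
Thus $Z(2r)\lesssim Z(r/4)^{5/6}$, and $Z$ is bounded. All assertions follow,
using \eqref{kin2}, \eqref{level}, and the maximum principle for $\Phi$. \QED

Away from the positive axis, $\Phi$ is much smaller in the mean.

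\begin{lemma}\label{outer}
We have $\int_{\Sigma_r}|\Phi|\lesssim r\,e(r)$.
\end{lemma}

\proof Let $\ell_j=2^j\ell_0$, where $\ell_0=|\Phi(-r,0)|+r^{-13/12}$, and write
$M=M(\Sigma_r)$, $I=I(\Sigma_r)$. By \eqref{mono}, the function
$g_j=\min((|\Phi|-\ell_j)_+,\ell_j)$ vanishes on the segment $[-2r,-r]$ of the
axis. The Sobolev-Poincar\'e inequality
$\|g_j\|_{L^2(\Sigma_r)}\lesssim\|\nabla g_j\|_{L^1(\Sigma_r)}$ and
Lemma~\ref{band} give
\[
 \ell_j\,\bigl|\Sigma_r\cap\{|\Phi|\ge2\ell_j\}\bigr|\lesssim
 \Bigl(M+\frac I{\ell_0}\Bigr)\int_{\Sigma_r\cap\{\ell_j<|\Phi|<2\ell_j\}}\hat\omega\ .
\]
Summing over $j\ge0$, we obtain
$\int_{\Sigma_r}|\Phi|\lesssim\ell_0r^2+M^2+MI/\ell_0$. The last term is
$\lesssim r^{11/12}\log r$, and the other two are $\lesssim r\,e(r)$ by
\eqref{mono} and \eqref{kin1}. \QED

\section{Rigidity of the far field}\label{rigid}

In a parallel flow with zero pressure, one has $\uu=(\sqrt{2\Phi},0)$. The aim of
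this section is to show that our solution is close to such a flow. We introduce
\[
 a=(1+|z|^2)^{-7/24}\ ,\quad s=\max\bigl(a,\sqrt{2\Phi_+}\bigr)\ ,\quad
 h=\tfrac12s^2-\Phi\ ,\quad w=u_1-\I u_2\ .
\]
The functions $s$ and $h$ are locally Lipschitz, $s\lesssim|z|^{-1/3}$, $h\ge0$,
and $h=0$ where $s>a$. We define a nonnegative function $\mu$ on $H$ by $\mu=0$ in
$B_{R_0}$ and, outside that disc,
\[
 \mu=\frac\omega s\,|w-s|^2\quad\hbox{if }s>a\ ,\qquad
 \mu=a\,\omega\quad\hbox{if }s=a\ .
\]
Finally, let $D=\partial_x+\I\partial_y$, and
\[
 \Gamma=\tfrac12(w-s)^2-h=\tfrac12w^2-sw+\Phi\ ,\qquad
 \lambda=\dv(s\uu)+\omega_y\ .
\]

\begin{lemma}\label{ident}
In $H$ we have
\begin{equation}\label{DGamma}
 D\Gamma=\I\mu-2\I h_y+\cE\ ,\qquad \Re\cE=f_1-\lambda\ ,
\end{equation}
where $(|\cE|-\epsilon\mu)_+\in L^1(H)$ for every $\epsilon>0$.
\end{lemma}

\proof We take the first relation as the definition of $\cE$, which is then
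locally bounded. Since $Dw=-\I\omega$ and
$D\Phi=-\I\omega\bar w+\I D\omega+f_1+\I f_2$, we have
\[
 D\Gamma=\I\omega(s-2u_1)+\I D\omega-wDs+f_1+\I f_2\ .
\]
The real part is $f_1-\lambda$. Let now $|z|>R_0$. Where $s>a$ we have
$sDs=D\Phi$, hence
\[
 D\Gamma=\I\,\frac\omega s\,|w-s|^2-\I\,\frac{w-s}s\,D\omega\ .
\]
Almost everywhere on the set $\{s=a\}$, we have $Ds=Da$ and
$\omega u_1=\omega_x-\Phi_y=\omega_x+h_y-aa_y$, so that
$|\cE|\lesssim|\nabla\omega|+(|\uu|+a)|\nabla a|$. In both cases, Young's
inequality gives
\[
 |\cE|\le\epsilon\mu+C_\epsilon\Bigl(\frac{|\nabla\omega|^2}{a\hat\omega}
 +\frac{|z|^{-10}}a+(|\uu|+a)|\nabla a|\Bigr)\ .
\]
By \eqref{kin1} and \eqref{upperint}, the integral of the last expression in
parentheses over $A_r$ is $\lesssim r^{-1/12}\log r$. This is summable over
dyadic $r$. \QED

\begin{proposition}\label{defect}
We have
\begin{equation}\label{finite}
 \int\mu+\int_\R\bigl((u_1-s)^2+h\bigr)(x,0)\dd x<\infty\ .
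\end{equation}
Moreover $\lambda\in L^1(H)$, and the number $F_*=2\int\lambda$ satisfies
$F_*\ge F$.
\end{proposition}

\proof Fix $\kappa\in[\frac34,1)$ and $\Lambda\ge2$. For large $R$ we use the
holomorphic weight
\[
 X=W^{-\kappa}\ ,\qquad W=1-\I\Lambda-\I z/R\ .
\]
As $\Re W\ge1$ in $H$, the function $X_1=\Re X$ satisfies
$\cos(\kappa\pi/2)|X|\le X_1\le1$. In the sector $\theta\le\pi/8$ we have
$|\Im W|\ge2\Re W$, hence $\pi/2<(1+\kappa)|\arg W|<\pi$ and
\[
 \partial_yX_1=-\frac\kappa R\,\Re\bigl(W^{-1-\kappa}\bigr)\ge0\ .
\]
In the rest of $H$ we use Lemma~\ref{outer} and the bound $h\le|\Phi|+a^2$. We
obtain
\begin{equation}\label{bad}
 b(R):=2\int(\partial_yX_1)_-\,h\lesssim\frac1R+\sum_{r\ {\rm dyadic}}
 \frac rR\Bigl(1+\frac rR\Bigr)^{-7/4}e(r)\lesssim1\ .
\end{equation}

We multiply \eqref{DGamma} by $X$, integrate over $H\cap B_\rho$, and take the
imaginary part. Here $\rho\to\infty$ along the radii given by
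Proposition~\ref{upper}. On these circles $|\Gamma|+h\lesssim\rho^{-1/3}$, so
that they contribute $O(\rho^{2/3-\kappa})=o(1)$. Since $\Gamma$ is real on the
axis, the result is
\begin{multline}\label{weighted}
 \int_{B_\rho}X_1\mu+\int_{-\rho}^\rho X_1\bigl(\tfrac12(u_1-s)^2+h\bigr)\dd x\\
 =-\Im\int_{B_\rho}X\cE-2\int_{B_\rho}h\,\partial_yX_1+o(1)
 \le-\Im\int_{B_\rho}X\cE+b(R)+o(1)\ .
\end{multline}
By Lemma~\ref{ident} with $\epsilon=\frac12\cos(\kappa\pi/2)$, the term containing
$\cE$ is at most $\frac12\int_{B_\rho}X_1\mu+C$. We let $\rho\to\infty$, and then
$R\to\infty$. As $X$ converges pointwise to $X_0=(1-\I\Lambda)^{-\kappa}$,
Fatou's lemma gives \eqref{finite}. In particular $\cE$ and $\lambda$ are
integrable.

For $x<-R_0$ we have $\Phi(x,0)\le0$, hence $s=a$ and $h\ge|\Phi|$ there. Since
$a(\cdot,0)\in L^2(\R)$, it follows from \eqref{finite} that $e(r)\to0$. By
\eqref{bad}, $b(R)\to0$. Passing again to the limit in \eqref{weighted}, we find
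$\Im(X_0\int\cE)\le0$. Finally we let $\kappa\to1$ and $\Lambda\to\infty$, so
that $\arg X_0\to\pi/2$. This gives $\frac12(F-F_*)=\Re\int\cE\le0$. \QED

\begin{corollary}\label{close}
We have
\begin{equation}\label{close1}
 \int_{A_r\cap\{s=a\}}\omega\lesssim r^{7/12}\ ,\qquad
 \int_{A_r}|\nabla s+\omega\ee_2|\lesssim r^{5/8}\ .
\end{equation}
For any $K>0$, the integral of $|w-s|$ over the rectangle $|x|<KR$,
$0<y<KR^{2/3}$ is $o(R^{4/3})$ as $R\to\infty$.
\end{corollary}

\proof The first bound is immediate from \eqref{finite}. It controls the
contribution of $\{s=a\}$ to the second one. Where $s>a$, \eqref{vort} gives
$s|\nabla s+\omega\ee_2|\le\omega|w-s|+|\nabla\omega|$, and by \eqref{upperint},
\[
 \int_{A_r\cap\{s>a\}}\frac{\omega|w-s|}s\le
 \Bigl(\int\mu\int_{A_r}\frac\omega a\Bigr)^{1/2}\lesssim r^{5/8}\ ,\qquad
 \int_{A_r}\frac{|\nabla\omega|}a\lesssim r^{7/12}\sqrt{\log r}\ .
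\]
Next, $w-s$ vanishes at infinity and $|D(w-s)|=|\nabla s+\omega\ee_2|$. By the
Cauchy-Pompeiu formula,
\[
 |w-s|(z)\le\frac1{2\pi}\int_{\R^2}\frac{|\nabla s+\omega\ee_2|(z')}{|z-z'|}\dd z'\ .
\]
The integral of $|z-z'|^{-1}$ over the rectangle is $\lesssim R^{2/3}\log R$ for
all $z'$, and $\lesssim R^{5/3}/|z'|$ if $|z'|\ge4KR$. The integral of $|w-s|$ is
therefore $\lesssim R^{2/3+5/8}\log R=o(R^{4/3})$. \QED

\section{Asymptotics in scaling variables}\label{scaling}

From now on we assume that $F\neq0$, so that $F_*\ge F>0$. For large $R$ we
introduce the variables $\xi=x/R$, $\zeta=y/R^{2/3}$, and the rescaled functions
\[
 \uu_R=R^{1/3}\uu\ ,\quad s_R=R^{1/3}s\ ,\quad\psi_R=R^{-1/3}\psi\ ,\quad
 \omega_R=R\,\omega\ .
\]
The jet \eqref{jet} is invariant under this transformation. We have
$s_R\lesssim\xi^{-1/3}$. Let $0<\delta<K$. On the set $\delta<\xi<K$, $0<y<2KR$,
the function $\omega_R$ is nonnegative and bounded in
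$L^1\cap L^\infty(\dd\xi\dd\zeta)$. By Corollary~\ref{close},
\begin{equation}\label{scaled}
\begin{array}{ll}
 \displaystyle\epsilon_R(\xi):=\int_0^{2KR^{1/3}}|\partial_\zeta s_R+\omega_R|\dd\zeta
 \to0&\hbox{in }L^1(\delta,K)\ ,\\[3mm]
 \uu_R-(s_R,0)\to0&\hbox{in }L^1_{\rm loc}(\R^2)\ .
\end{array}
\end{equation}
We do not know that $\psi$ is increasing in $y$. We therefore perform the
classical von Mises transformation with $s$ in place of $u_1$, and define
$\sigma_R$ by
\[
 q_R(\xi,\zeta)=\int_0^\zeta s_R(\xi,\zeta')\dd\zeta'\ ,\qquad
 \sigma_R\bigl(\xi,q_R(\xi,\zeta)\bigr)=s_R(\xi,\zeta)\ .
\]
Since $s\ge a$, the map $q_R(\xi,\cdot)$ is an increasing bijection of $\R$. The
function $\sigma_R(\xi,\eta)$ is even in $\eta$.

\begin{lemma}\label{weak}
Let $\varphi\in C_c^\infty(\R^2)$ be even in $\eta$, and let $0<\delta<1$. Then
\begin{equation}\label{weakPME}
 \limsup_{R\to\infty}\Bigl|\int_\delta^\infty\!\!\int_\R\bigl(\sigma_R\varphi_\xi
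 +\tfrac12\sigma_R^2\varphi_{\eta\eta}\bigr)\dd\eta\dd\xi+F_*\varphi(0,0)\Bigr|
 \le C_\varphi\,\delta^{1/3}\ .
\end{equation}
Along any sequence $R\to\infty$, $\sigma_R$ is relatively compact in
$L^1_{\rm loc}((0,\infty)\times\R)$.
\end{lemma}

\proof Take $K>1$ such that $\varphi=0$ for $|\xi|+|\eta|\ge K$, and let
$\Psi(\xi,\eta)=\int_0^\eta\varphi(\xi,\eta')\dd\eta'$. Let $\chi$ be a smooth
cut-off function of $y/R$, equal to $1$ for $y\le KR$ and to $0$ for $y\ge2KR$.
We first evaluate $\varphi$, $\Psi$ and their derivatives at $(\xi,\psi_R)$. As
$\lambda$ is integrable,
\[
 \int\chi\varphi\,(\uu\cdot\nabla s+\omega_y)=\int\chi\varphi\lambda
 \longrightarrow\tfrac12F_*\varphi(0,0)\ .
\]
The function $P=R^{1/3}\Psi$ vanishes on the axis, and
$\varphi\,\uu\cdot\nabla s=P_ys_x-P_xs_y+R^{-2/3}\Psi_\xi s_y$. Integrating by
parts and using \eqref{close1}, we find
\begin{align*}
 \int\chi\varphi\,\uu\cdot\nabla s&=R^{-2/3}\int\chi\Psi_\xi s_y-\int\chi_yPs_x
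 =-R^{-2/3}\int\chi\Psi_\xi\,\omega+o(1)\ ,\\
 \int\chi\varphi\,\omega_y&=-R^{-1/3}\int\chi\varphi_\eta\,\omega u_1+o(1)\ .
\end{align*}

In the last integral we may replace $u_1$ by $s$. Indeed, the integral of
$\omega|u_1-s|$ over $A_r\cap\{s>a\}$ is
$\lesssim(\int_{A_r}\omega s)^{1/2}\lesssim r^{1/6}$, and $\omega s=\mu$ on
$A_r\cap\{s=a\}$. For the remaining term, we test $-\Delta\psi=\omega$ with a
cut-off function times the truncation of $\psi$ at $\pm KR^{1/3}$. This shows that
the integral of $|\uu|^2$ over $A_r\cap\{|\psi_R|<K\}$ is
$\lesssim R^{1/3}M(A_r)$. Hence
\[
 \int_{A_r\cap\{s=a,\ |\psi_R|<K\}}\omega|\uu|\lesssim
 \bigl(r^{-1}r^{7/12}\bigr)^{1/2}\bigl(R^{1/3}r^{2/3}\bigr)^{1/2}=R^{1/6}r^{1/8}\ .
\]
The sum of these errors over dyadic $r\lesssim R$ is $o(R^{1/3})$. We have thus
shown that
\begin{equation}\label{weak1}
 -\iint\chi\,\omega_R\,\bigl(\Psi_\xi(\xi,\psi_R)+s_R\varphi_\eta(\xi,\psi_R)\bigr)
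 \dd\xi\dd\zeta=\tfrac12F_*\varphi(0,0)+o(1)\ .
\end{equation}
The region $\xi<\delta$ is contained in $B_{2\delta R}\cup\{\theta>\pi/8\}$. By
\eqref{kin1} and \eqref{upperint}, it contributes $O(\delta^{1/3})+o(1)$.

For $\xi>\delta$, we claim that $\psi_R$ can be replaced by $q_R$ in
\eqref{weak1}. Given $\zeta_0>1$, this follows from \eqref{scaled} in the region
$\zeta<\zeta_0$. For $\zeta>\zeta_0$, the integrand changes only where
$q_R<K$ or $\psi_R<K$. If $q_R(\xi,\zeta_0)<K$, then $s_R<K/\zeta_0$ at some point
below $\zeta_0$, so that
$\int_{\zeta_0}^\infty\chi\omega_R\dd\zeta\le K/\zeta_0+\epsilon_R(\xi)$. On the
other hand,
\[
 \omega\,\one_{\psi_R<K}\le-\Delta\min(\psi,KR^{1/3})\quad
 \hbox{in }H\setminus\bar B_{R_0}\ ,
\]
and $\psi$ is bounded from below in $H$ by Lemma~\ref{BS}. We test this inequality
with a cut-off function equal to $1$ for $\delta<\xi<K$,
$\zeta_0R^{2/3}<y<2KR$, whose Laplacian has $L^1$ norm
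$\le C_\delta(R^{1/3}/\zeta_0+1)$. In both cases the integral of $\chi\omega_R$
over the set in question is at most $C_\delta/\zeta_0+o(1)$. As $\zeta_0$ is
arbitrary, the claim is proved.

We now replace $\omega_R$ by $-\partial_\zeta s_R$, using \eqref{scaled}, and
integrate by parts in $\zeta$. There are no boundary terms, since $\Psi_\xi$ and
$\varphi_\eta$ vanish for $\eta=0$. Where $\chi\neq1$, we have
$q_R\gtrsim R^{1/12}$, hence $q_R>K$. The term containing $\chi_\zeta$ is bounded
by the mean value of $Cs_R$ over $\delta<\xi<K$, $KR<y<2KR$, which is
$O(R^{-1/6})$ by Lemma~\ref{outer}. After the change of variables
$\dd\eta=s_R\dd\zeta$, we obtain \eqref{weakPME}.

To prove compactness, take $\varphi=\beta(\xi)\gamma(\eta)$ with $\gamma$ fixed
and $\beta$ supported in $(\delta,K)$. The errors above are then
$o(1)\|\beta\|_{C^1}$, uniformly in $\beta$. Thus
$m_R(\xi)=\int_\R\sigma_R\gamma\dd\eta$ satisfies
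\[
 \Bigl|\int_\delta^K m_R\beta'\dd\xi\Bigr|\le C\|\beta\|_\infty+o(1)\|\beta'\|_\infty\ .
\]
Choosing $\beta(\xi)=\int_{\xi-\tau}^\xi g$ with $|g|\le1$ arbitrary, we see that
$m_R(\cdot+\tau)-m_R$ has norm at most $C\tau+o(1)$ in $L^1$ of compact
subintervals. Hence $m_R$ is relatively compact in $L^1_{\rm loc}$. By
\eqref{scaled}, $\partial_\eta\sigma_R$ is bounded in $L^1_{\rm loc}$, and the
compactness of $\sigma_R$ follows by mollification in $\eta$. \QED

\begin{proposition}\label{mean}
We have $F_*=F$. As $R\to\infty$, $s_R\to u_B$ and $\uu_R\to(u_B,0)$ in
$L^1_{\rm loc}((0,\infty)\times\R)$.
\end{proposition}

\proof By Lemma~\ref{weak}, any limit point $\sigma$ of $\sigma_R$ is a
distributional solution of
\[
 \sigma_\xi=\tfrac12(\sigma^2)_{\eta\eta}\ ,\qquad\sigma(0,\cdot)=F_*\delta_0\ ,
 \qquad0\le\sigma\lesssim\xi^{-1/3}\ .
\]
Testing with $\exp(-\sqrt{1+\eta^2}/n)$, applying Gronwall's lemma and letting
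$n\to\infty$, we see that $\int_\R\sigma\dd\eta=F_*$. By a theorem of M.~Pierre
\cite{Pi}, a nonnegative solution of the porous medium equation which is bounded
in $L^1$, and bounded away from the initial time, is determined by its initial
measure. Therefore $\sigma$ is the Barenblatt solution
\begin{equation}\label{Baren}
 \sigma(\xi,\eta)=\xi^{-1/3}\Bigl(6\alpha_*^2-\frac{\eta^2}{6\xi^{2/3}}\Bigr)_+\ ,
 \qquad48\alpha_*^3=F_*\ .
\end{equation}

Let $\psi_*,u_*,\omega_*$ denote the jet \eqref{jet} with parameter $\alpha_*$.
Then $\psi_*(\xi,\cdot)$ is the solution of $q'=\sigma(\xi,q)$, $q(0)=0$. Along a
subsequence, for almost every $\xi$, we have $\epsilon_R(\xi)\to0$ and
$\sigma_R(\xi,\cdot)\to\sigma(\xi,\cdot)$ in $L^1_{\rm loc}$. On bounded subsets
of $[0,\infty)$, the function $\sigma_R(\xi,\cdot)$ differs by at most
$\epsilon_R(\xi)$ from a nonincreasing one. It therefore converges locally
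uniformly for $\eta>0$, and stays between two positive constants near $\eta=0$.
Since $\partial_\zeta q_R=\sigma_R(\xi,q_R)$, we conclude that $q_R\to\psi_*$ and
$s_R\to u_*$ for all $\zeta>0$. Thus $s_R\to u_*$ in $L^1_{\rm loc}$.

In view of \eqref{scaled}, it remains to show that $F_*\le F$. In the integral
defining $N(-R)$, we put $z=(R\xi,R^{2/3}\zeta)$ and
$z'=(R\xi+R^{2/3}\tau,R^{2/3}\zeta')$. On compact subsets of
$\{\xi,\zeta,\zeta'>0,\ \tau\ne0\}$, the integrand of $R\,N(-R)$ becomes
$R^2k_{-R}\,\omega_R(\xi,\zeta)\,\omega_R(\xi+R^{-1/3}\tau,\zeta')$, and
\[
 R^2k_{-R}\longrightarrow\frac{k_*}{(1+\xi)^2}\ ,\qquad
 k_*=\frac2\pi\,\frac{\tau^2\zeta\zeta'}
 {(\tau^2+(\zeta-\zeta')^2)(\tau^2+(\zeta+\zeta')^2)}\ ,
\]
uniformly. By \eqref{scaled}, the integrals of $\omega_R$ against test functions
of $\zeta$ converge {\it strongly} in $L^1_{\rm loc}(\dd\xi)$ to those of
$\omega_*$. As $\omega_R$ is bounded, the product of the two vorticities converges
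weakly to $\omega_*(\xi,\zeta)\omega_*(\xi,\zeta')$. Now $k_{-R}\ge0$ and
$\int_\R k_*\dd\tau=\min(\zeta,\zeta')$. Moreover,
\[
 \int_0^\infty\!\!\int_0^\infty\min(\zeta,\zeta')\,\omega_*(\xi,\zeta)
 \omega_*(\xi,\zeta')\dd\zeta\dd\zeta'=\int_0^\infty u_*^2\dd\zeta=\frac{F_*}2\ .
\]
Integrating against $(1+\xi)^{-2}\dd\xi$, we obtain
$\liminf R\,N(-R)\ge F_*/2$. Lemma~\ref{angular} gives $F_*\le F$. \QED

\begin{corollary}\label{lines}
Given an open interval $J\subset(0,\infty)$ and $K>0$, there exist $\xi_R\in J$
such that $s_R-u_B$, $\psi_R-\psi_B$ and $\omega_R-\omega_B$ tend to zero
uniformly on $\{\xi_R\}\times[-K,K]$. Moreover, $x^{1/3}s(x,0)\to6\alpha^2$ as
$x\to+\infty$.
\end{corollary}

\proof By \eqref{upperint}, $\partial_\zeta\omega_R$ is bounded in
$L^2_{\rm loc}$. Using \eqref{scaled} and Proposition~\ref{mean}, we choose
$\xi_R$ in a compact subset of $J$ so that, on the corresponding segment,
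$\partial_\zeta\omega_R$ is bounded in $L^2$ while
$\partial_\zeta s_R+\omega_R$, $s_R-u_B$ and $\uu_R-(u_B,0)$ tend to zero in
$L^1$. The first assertion follows. It implies the second one, because $s(x,0)$
is nonincreasing for $x>R_0$ by \eqref{mono}. \QED

\section{Pointwise asymptotics}\label{pointwise}

Convergence in the mean does not rule out isolated disturbances whose length is
comparable to the width of the jet. To exclude them, we observe that the integrals
in \eqref{finite} are invariant under the corresponding rescaling. Let $C_0$ be
such that $|z||\omega|\le C_0$.

\begin{lemma}\label{shear}
Let $x_n\to+\infty$, and write $z=x_n+x_n^{2/3}(\tau+\I\zeta)$. Along a
subsequence, $x_n^{1/3}\uu$ converges locally uniformly in $(\tau,\zeta)$. In a
strip $|\zeta|<\zeta_*\le\infty$, the limit has the form $(V(\zeta),0)$, where $V$
is even and positive, $V(0)=6\alpha^2$, $|V'|\le C_0$, and $V(\zeta_*)=0$ if
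$\zeta_*<\infty$.
\end{lemma}

\proof Let $\nu_n=x_n^{-1/3}$, and consider $w_n=w/\nu_n$, $s_n=s/\nu_n$,
$\Phi_n=\Phi/\nu_n^2$, $\omega_n=x_n\omega$ as functions of $\tau+\I\zeta$. On
compact sets, $|\omega_n|\le C_0+o(1)$. On the axis, $s_n\to6\alpha^2$ by
Corollary~\ref{lines}, and $w_n-s_n\to0$ in $L^2_{\rm loc}$ by \eqref{finite}.
The first formula in \eqref{BSlaw} then bounds
$\int|\omega_n|\,\zeta\,(1+\tau^2+\zeta^2)^{-1}$, and the second one shows that
$w_n$ is locally bounded. Since
\[
 Dw_n=-\I\omega_n\ ,\qquad D(\Phi_n-\I\nu_n\omega_n)=-\I\omega_n\bar w_n\ ,
\]
and since $\Phi_n$ is real and locally bounded on the axis, elliptic estimates
give a subsequence along which $w_n$ and $\Phi_n$ converge locally uniformly. We
call the limits $w_\infty,\Phi_\infty$. Then
$s_n\to s_\infty=\sqrt{2(\Phi_\infty)_+}$.

Let $\cO$ be the component of $\{\Phi_\infty>0\}$ which contains the axis. On
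compact subsets of $\cO$, for large $n$,
\[
 D(w_n-s_n)=\I\,\frac{\omega_n(\bar w_n-s_n)-\nu_nD\omega_n}{s_n}\ .
\]
On such sets the integral of $|\omega_n||w_n-s_n|^2/s_n$ tends to zero by
\eqref{finite}, and that of $\nu_n^2|\nabla\omega_n|^2$ is $O(x_n^{-1/3})$ by
\eqref{upperint}. Hence $w_\infty-s_\infty$ is holomorphic in $\cO$. It vanishes
on the axis, thus everywhere in $\cO$. The limiting velocity is therefore
$(s_\infty,0)$ in $\cO$, and $\partial_\tau s_\infty=0$ there by
incompressibility. As $s_\infty=0$ on $\partial\cO$, the set $\cO$ is a
horizontal strip. Finally, $-V'$ is the weak limit of $\omega_n$. \QED

We can now prove the main result of this paper.

\begin{theorem}\label{main}
Let $\ff\in C_c^\infty(\R^2)^2$ be symmetric, with $F\ne0$. Let $\uu$ be a smooth
symmetric solution of \eqref{NS} such that $\nabla\uu\in L^2(\R^2)$ and
$y\,\omega\ge0$ outside a compact set. Then $F>0$. If $u_B,\omega_B$ are the
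velocity and the vorticity of the jet \eqref{jet}, we have
\begin{equation}\label{mainom}
 \lim_{|z|\to\infty}|z|\,|\omega(z)-\omega_B(z)|=0\ ,
\end{equation}
and, for every $K>0$,
\begin{equation}\label{mainu}
 \lim_{x\to+\infty}\ \sup_{|y|\le Kx^{2/3}}x^{1/3}\,
 \bigl|\uu(x,y)-(u_B(x,y),0)\bigr|=0\ .
\end{equation}
\end{theorem}

\proof We already know that $F>0$. Suppose that all profiles $V$ given by
Lemma~\ref{shear} coincide with $u_B(1,\cdot)$ on $[0,\zeta_0]$. This is true for
$\zeta_0=0$. Set
\[
 V_0=u_B(1,\zeta_0)\ ,\qquad\zeta_1=\zeta_0+\frac{V_0}{2C_0}\ ,\qquad
 \eta_1=\psi_B(1,\zeta_0)+\frac{V_0^2}{8C_0}\ .
\]
Every profile satisfies $V\ge V_0/2$ on $[0,\zeta_1]$. Hence, for large $x$ and
$|y|\le\zeta_1x^{2/3}$, we have $x^{1/3}u_1\ge V_0/3$ and $x^{1/3}|\uu|\le C$. In
this region we can use $(\xi,\eta)=(\xi,\psi_R)$ as coordinates. If $\epsilon>0$
is small and $R$ is large, they cover the rectangle $|\xi-1|\le\epsilon$,
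$|\eta|\le\eta_1+\epsilon$.

Let $g$ be the Lipschitz function defined by
$\omega_B(1,\zeta)=g(\psi_B(1,\zeta))$ and extended by zero for
$|\eta|\ge6\alpha$. By Corollary~\ref{lines}, there are $\xi^-\in(1-\epsilon^3,1)$
and $\xi^+\in(1,1+\epsilon^3)$ such that
$|\omega_R-g(\eta)|\le C\epsilon^3+o(1)$ for $\xi=\xi^\pm$. Given
$|\eta_0|\le\eta_1$, we consider
\[
 B=(\psi_R-\eta_0)^2+C_1(\xi-\xi^-)
\]
on the set $\xi^-<\xi<\xi^+$, $|\eta-\eta_0|<\epsilon$. In the original variables,
\[
 \uu\cdot\nabla B-\Delta B=C_1R^{-1}u_1-2R^{-2/3}|\uu|^2
 +2R^{-1/3}(\psi_R-\eta_0)\,\omega\ .
\]
Each term has size $R^{-4/3}$, and the sum is nonnegative if $C_1$ is large
enough, independently of $R$ and $\epsilon$. The maximum principle gives
\[
 |\omega_R-g(\eta_0)|\le C\epsilon+o(1)+C\epsilon^{-2}B\ .
\]
At the point $(1,\eta_0)$, the right-hand side is at most $C\epsilon+o(1)$. Thus
$\omega_R-g(\psi_R)\to0$ uniformly for $\xi=1$, $|\eta|\le\eta_1$.

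It follows that the primitive $q(\zeta)=\int_0^\zeta V$ of any profile solves
$-q''=g(q)$ as long as $q\le\eta_1$. It has the same initial data as
$\psi_B(1,\cdot)$, so both functions agree on that range. Since
$u_B(1,\zeta)\le V_0$ for $\zeta\ge\zeta_0$, we can replace $\zeta_0$ by
$\zeta_0+V_0/(8C_0)$. As $u_B(1,\cdot)$ is positive and continuous, any given
$K$ is reached in finitely many steps. This proves \eqref{mainu}, and also
\eqref{mainom} in the region $|y|\le Kx^{2/3}$, $x>0$.

Let $\cO_K$ be the complement of that region in $H$, and let $0<\epsilon<1$. If
$K$ is large enough, then for large $|z|$ we have $|z|\,\omega_B\le\epsilon$ in
$\cO_K$ and $|z|\,\omega\le\epsilon$ on $\partial\cO_K$. Increasing $K$ if needed,
we also have, for large $r$,
\[
 \int_{A_r\cap\cO_K}\omega\le\epsilon\,r^{2/3}\ .
\]
Indeed, $\Sigma_r$ contributes $O(r^{1/2})$. In the rest of $A_r$ we take $R=r$
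and note that the integral of $\omega_R$ above a height $\zeta$ is at most
$s_R(\xi,\zeta)+\epsilon_R(\xi)$, where $s_R\to u_B$ in the mean.

Suppose now that $\omega(z)>\ell\ge\epsilon/r$ at a point $z\in\cO_K$ with
$|z|=2r$. By the maximum principle, there is a path from $z$ to $\bar B_{R_0}$
along which $\omega>\ell$. It cannot leave $\cO_K$ before it reaches the circle
$|z|=r$. Hence $\omega$ takes all values in $(0,\ell)$ on each arc
$\{|z|=\rho\}\cap\cO_K$, $r<\rho<2r$. The proof of \eqref{length}, carried out in
$A_r\cap\cO_K$, gives $r^2\ell^2\lesssim Q(r)\,\epsilon\,r^{2/3}\lesssim\epsilon$.
Therefore $|z|\,\omega\lesssim\sqrt\epsilon$ in $\cO_K$ for large $|z|$, and
\eqref{mainom} is proved. \QED

Combining \eqref{mainom} with the bound $\int_{A_r}\omega\lesssim r^{2/3}$, we
obtain an exact law for the enstrophy of the far field.

\begin{corollary}
Under the assumptions of Theorem~\ref{main},
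\[
 \lim_{R\to\infty}R^{1/3}\int_{\R^2\setminus B_R}\omega^2
 =\frac{576}5\Bigl(\frac F{48}\Bigr)^{5/3}.
\]
\end{corollary}

\begin{remark}
If $y\,\omega\le0$ near infinity, the theorem applies after the reflection
$x\mapsto-x$. It also covers symmetric flows outside an obstacle with zero total
flux. Indeed, cutting off the stream function and the pressure turns such a flow
into a solution of \eqref{NS}, and $F$ is then the flux of momentum through any
large circle.
\end{remark}

\section{Existence of admissible solutions}\label{exist}

It remains to verify the hypotheses of Theorem~\ref{main} for explicit classes of
forces.

\begin{proposition}\label{existence}
Let $\ff_0\in C_c^\infty(\R^2)^2$ be symmetric, with net force $F_0>0$, and let
$\ff=\gamma\ff_0$ with $\gamma>0$. Then \eqref{NS} has an admissible solution in
each of the following cases:\\
{\bf (a)} $y\rot\ff_0\ge0$ in $\R^2$, and $\gamma$ is arbitrary;\\
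{\bf (b)} $\gamma$ is sufficiently small, depending on $\ff_0$.
\end{proposition}

\proof We add a damping term $\epsilon\uu$ to the left-hand side of \eqref{NS}.
For $0<\epsilon<1$, Galerkin's method and elliptic regularity give a symmetric
solution which belongs to $H^k(\R^2)$ for all $k$. The energy estimates for $\uu$
and $\omega$, and Kato's inequality for $|\omega|$ in $H$, read
\begin{gather*}
 \|\nabla\uu\|_{L^2}^2\le\int_{\R^2}\ff\cdot\uu\ ,\qquad
 \|\nabla\omega\|_{L^2}\le\|\ff\|_{L^2}\ ,\\
 \epsilon\int|\omega|+\int_\R|\omega_y(x,0)|\dd x\le\int|\rot\ff|\ .
\end{gather*}
The first equality in \eqref{thetaid} holds for all $t\in\R$, with the additional
term $\epsilon\int\theta_t\omega$ on the left. Hence
$|\int\omega\,\uu\cdot\nabla\theta_t|\le C\gamma$. Let $\bar u(\rho)$ be the mean
of $u_1$ on the circle $|z-t|=\rho$. By \eqref{meanvel},
\[
 -\int\omega\,\bar u\,\ee_1\cdot\nabla\theta_t
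 =-\pi\int_0^\infty\bar u\,\bar u'\dd\rho=\frac\pi2\,u_1(t,0)^2\ .
\]
By Wirtinger's inequality on circles, the contribution of $\uu-\bar u\ee_1$ is at
most $C\|\nabla\uu\|_{L^2}^2$. Thus
$u_1(t,0)^2\le C(\gamma+\|\nabla\uu\|_{L^2}^2)$, a variant of the basic velocity
estimate of \cite{GKR}. On bounded sets,
$|\uu-\uu(0)|\le C\|\nabla\uu\|_{H^1}$. Together with the energy estimates, this
bounds $\|\nabla\uu\|_{H^1}$ and $\sup_t|u_1(t,0)|$ uniformly in $\epsilon$. Both
quantities are $O(\sqrt\gamma)$ as $\gamma\to0$.

In case {\bf (a)}, $\omega\ge0$ in $H$ by the maximum principle. In case
{\bf (b)}, let $\gamma,\epsilon\to0$. Then $\uu\to0$ locally uniformly, and the
odd function $\omega/\gamma$ has its gradient bounded in $L^2$. It therefore
converges in $C^1_{\rm loc}$ to the odd solution of
$-\Delta\omega_0=\rot\ff_0$ with $\nabla\omega_0\in L^2$, which satisfies
\[
 \omega_0(z)=\frac y{2\pi|z|^2}\bigl(F_0+O(|z|^{-1})\bigr)\ .
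\]
So there is $R_0$ such that $\omega\ge0$ on the upper half-circle of radius $R_0$
for all small $\gamma,\epsilon$. By the maximum principle, $\omega\ge0$ in
$H\setminus B_{R_0}$.

In both cases $\epsilon\int\theta_t\omega\ge-C/|t|$ for $t\le-2R_0$, and the proof
of Lemma~\ref{angular} gives $N(t)\le C/|t|$ uniformly in $\epsilon$. By
\eqref{ymom} and \eqref{meanvel}, the mean of $\uu$ on the circle $|z|=r$ is
$O(r^{-1/2})$, uniformly in $\epsilon$. As $\epsilon\to0$, a subsequence converges
locally to a smooth symmetric solution of the undamped equations which inherits
all these properties. Every solution with finite Dirichlet integral outside a disc
converges uniformly to a constant at infinity \cite{KPR}. Here that constant must
be zero. \QED

\begin{corollary}
For the forces of Proposition~\ref{existence}, problem \eqref{NS} has a solution
which satisfies \eqref{mainom} and \eqref{mainu}. This is the case, for instance,
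if $\ff=(f_1,0)$ where $f_1\in C_c^\infty(\R^2)$ is nonzero, even in $y$, and
nonincreasing in $|y|$.
\end{corollary}

\appendix
\section{Estimates on the Biot-Savart kernel}\label{kernel}

The Green function and the Poisson kernel of $H$ are
\[
 G(z,z')=\frac1{2\pi}\log\frac{|z-\bar z'|}{|z-z'|}\ ,\qquad
 P_t(z)=\frac y{\pi|z-t|^2}\ .
\]
In this appendix we write $\rho=|z-t|$ and $\rho'=|z'-t|$.

\begin{lemma}\label{BS}
Let $\uu$ be a smooth, symmetric, divergence free vector field which vanishes at
infinity. Assume that $\nabla\uu\in L^2$, and that $\omega$ is bounded and
nonnegative in $H\setminus B_{R_0}$. Then
$\psi(z)=\int G(z,z')\omega(z')\dd z'$,
\begin{equation}\label{BSlaw}
 u_1(t,0)=\int P_t\,\omega\ ,\qquad
 |\uu(z)|\le\frac1\pi\int\frac{y'}d\,|\omega(z')|\dd z'\ ,
\end{equation}
and \eqref{form} holds, all integrals being absolutely convergent.
\end{lemma}

\proof Since $\Delta u_1=-\omega_y$, the mean $\bar u(\rho)$ of $u_1$ on the
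circle $|z-t|=\rho$ satisfies
\begin{equation}\label{meanvel}
 \bar u'(\rho)=-\frac1\pi\int_0^\pi\omega(t+\rho e^{\I\vartheta})
 \sin\vartheta\dd\vartheta\ .
\end{equation}
The sign condition thus implies $\int P_t|\omega|<\infty$, and the Green potential
of $\omega$ is well defined. Its difference $\psi_0$ with $\psi$ extends to an odd
harmonic function on $\R^2$, and
$\int_0^\pi|\psi_0(re^{\I\vartheta})|\sin\vartheta\dd\vartheta=o(r)$. All Fourier
coefficients of $\psi_0$ therefore vanish. Differentiation gives \eqref{BSlaw}.

Next, $-\uu\cdot\nabla\theta_t=\rho^{-1}\partial_\rho\psi$, and a direct
calculation shows that
\[
 \rho\,\partial_\rho G=-\frac{(\rho^2-\rho'^2)\,yy'}{\pi d^2}\ .
\]
The symmetric part of the kernel $\rho^{-1}\partial_\rho G$ is $k_t$. To check
absolute convergence, we use the variables $\tau=\log\rho$ and
$\vartheta=\theta_t$, in which $b=\rho|\omega|$ belongs to $L^2$ and
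$b\sin\vartheta$ to $L^1$. The integrand becomes
$b\,b'e^{\tau'-\tau}|\partial_\tau G|$. For $|\tau-\tau'|\ge1$ it is
$\lesssim b\,b'\sin\vartheta\sin\vartheta'$. For $|\tau-\tau'|\le1$ it is
$\lesssim b\,b'/(|\tau-\tau'|+|\vartheta-\vartheta'|)$, and Young's inequality
applies. \QED

\begin{lemma}\label{kin}
Let $U(t)=\int P_t\,\omega_+$. If $N(t)\lesssim1/|t|$ for $t\le-2R_0$, then
\begin{equation}\label{ymom}
 \int_{B_r}y\,\omega_+\lesssim r^{3/2}\ ,\qquad\int_{-2r}^{-r}U^2\dd t\lesssim1\ ,
\end{equation}
with constants depending only on that in the hypothesis. For an admissible
solution, \eqref{kin1} and \eqref{kin2} hold.
\end{lemma}

\proof We have $k_t=\frac\pi2P_t(z)P_t(z')\,n(t)^2/d^2$, where
$n(t)=\rho^2-\rho'^2$ is an affine function of $t$. The identity
$(z-z')(z-\bar z')=-n(t)+2(z-t)(x-x')$, and the one obtained by exchanging $z$
and $z'$, show that
\[
 d\le|n(t)|+\min(\rho,\rho')\,|n'(t)|\ .
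\]
Let $J=[-2r,-r]$ and $z,z'\in H\cap B_{4r}$. We divide $J$ into the maximal dyadic
subintervals $J'$ on which $\min(\rho,\rho')\ge|J'|$. On each of them
$\min(\rho,\rho')\le6|J'|$, so that the mean of $n^2$ is $\gtrsim d^2$, and
$\rho,\rho'$ vary at most by a factor two. Hence
\[
 \int_Jk_t(z,z')\dd t\gtrsim\int_JP_t(z)P_t(z')\dd t\ ,\qquad
 \int_J\Bigl(\int_{B_{4r}}P_t\,\omega_+\Bigr)^2\dd t\lesssim\int_JN\dd t\lesssim1\ .
\]
As $P_t\gtrsim y/r^2$ in $B_{4r}$, we obtain the first bound in \eqref{ymom}. It
implies $\int_{|z|>4r}P_t\,\omega_+\lesssim r^{-1/2}$ for $t\in J$, and the second
bound follows.

Now let $\uu$ be admissible. Since $U(t)=u_1(t,0)+O(t^{-2})$, \eqref{ymom} and
\eqref{Nbound} give $e(r)\lesssim1$. The quantity $m=1+\int_{-16r}^{-r/16}U\dd t$
satisfies $m^2\lesssim r\,e(r)$, and
\begin{equation}\label{mbound}
 r\int\frac{y\,|\omega|}{(r+|z|)^2}
 +\int_{r/4<|z|<8r,\ \theta>\pi/32}\omega\lesssim m\ .
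\end{equation}
We insert this into \eqref{BSlaw}. The points $z'$ at distance $\gtrsim r$ from
$z\in A_r'$ contribute $\lesssim m/r$ to $|\uu(z)|$. For the other ones we use
\[
 \frac{y'}d\le\frac1{|z-z'|}\ ,\qquad\int_\R\frac{y'}d\Big|_{y=0}\dd x=\pi\ ,\qquad
 \int_{B_r}\frac{y'}d\dd z\lesssim y'\log\Bigl(2+\frac r{y'}\Bigr)\ .
\]
With \eqref{ymom}, this proves \eqref{kin1} and the second bound in \eqref{kin2}.
It also shows that $M(A_r)\lesssim r^{1/2}+\int_{r/4<|z|<8r}\omega$. In view of
\eqref{mbound}, it remains to prove that
\begin{equation}\label{thin}
 \int_{A_r\setminus\Sigma_r}\omega\lesssim r\,\Omega^{1/3}\ ,\qquad\Omega=\Omega(r)\ .
\end{equation}

Let $L$ be the integral of $\omega$ over the layer
$(A_r\setminus\Sigma_r)\cap\{Y<y<2Y\}$. We claim that
\begin{equation}\label{layer}
 L^5\lesssim\Omega r^5/Y\ .
\end{equation}
If $Lr\le\Omega Y^3$, this follows from the bound $L\lesssim r^{3/2}/Y$ given by
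\eqref{ymom}. Otherwise, let $j\ge1$ be the integer part of
$(Lr/(\Omega Y^3))^{1/2}$, and take $t=-r$. For $z,z'$ in the layer we have
$|x-x'|\lesssim|\rho-\rho'|+Y$, hence
\[
 k_t(z,z')\gtrsim r^{-2}\min(v^2,v^{-2})\ ,\qquad v=|\rho-\rho'|/Y\ .
\]
We cut the layer by circles $\rho={\rm const}$ into $3j$ consecutive pieces, each
carrying the vorticity $L/(3j)$. Each piece has width $\gtrsim L/(j\Omega Y)$. We
arrange them in $j$ consecutive groups of three. At least half of the groups have
width $\lesssim r/j$. If $z$ lies in the first piece of such a group and $z'$ in
the third, our choice of $j$ gives $jY/r\lesssim v\lesssim r/(jY)$. Therefore
\[
 \frac1r\gtrsim N(-r)\gtrsim\frac1{r^2}\,\frac{L^2}j\Bigl(\frac{jY}r\Bigr)^2
 \gtrsim L^{5/2}\,Y^{1/2}\,\Omega^{-1/2}\,r^{-7/2}\ ,
\]
which is \eqref{layer}. We use this bound for dyadic $Y\ge\Omega^{-2/3}$, and the
trivial bound $L\lesssim\Omega Yr$ for smaller $Y$. Summation gives \eqref{thin}.
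\QED

\end{document}
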